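# Blunt weights and the Hodge filtration of cuspidal local systems

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected semisimple group over $\mathbf C$ with Lie algebra $\mathfrak g$. The cuspidal local systems on the nilpotent orbits of $\mathfrak g$ were classified, one type at a time, in [L84]. In [L23] Lusztig asks for a description of them by pure algebra, and he shows that their list can be read off from generic degrees. This leads to the following questions.

(i) Can the cuspidal local systems be obtained from the root datum by an argument which is the same in all types?

(ii) Can the corresponding $\mathcal D$-modules, together with their Hodge filtration, be described by pure algebra?

(iii) Do generic degrees occur in these $\mathcal D$-modules?

Our main result, Theorem 0.5, answers (ii) for every cuspidal local system. It attaches to each of them a family of positive polynomials in two variables, which in type $A$ includes the rational $q,t$-Catalan polynomials. One specialization of these polynomials answers (iii). The first half of the proof deals with (i).

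**0.2.** Let $T$ be a maximal torus of $G$ and let $\Phi$ be the set of roots. Let $e$ be a distinguished nilpotent element with orbit $O$, and let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $h\in\operatorname{Lie}T$. The eigenvalues of $\operatorname{ad}(h/2)$ are integers. Let $\mathfrak g_i$ be the $i$-eigenspace and let $\Phi_i$ be the set of roots in it. Let $L\subset P$ be the connected subgroups with Lie algebras $\mathfrak g_0\subset\mathfrak g_{\ge0}$. We set
$$V=\mathfrak g_1,\qquad n=\dim V=\dim L=\dim\mathfrak g^e,\qquad \delta=\sum_{\alpha\in\Phi_1}\alpha .$$
The group $A=Z_L(e)$ is finite and is the group of components of $Z_G(e)$. Thus a representation $\rho$ of $A$ defines an equivariant local system $\mathcal L_\rho$ on $O$.

For a real cocharacter $\lambda$ of $T$ let
$$w(\lambda)=\sum_{\alpha\in\Phi_1}|\alpha(\lambda)|-\sum_{\alpha\in\Phi_0}|\alpha(\lambda)|.$$
Borrowing a word from [L23], we call a character $\chi$ of $T$ *blunt* if
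$$|(2\chi+\delta)(\lambda)|<w(\lambda)\quad\text{for all }\lambda\ne0 .$$
An irreducible $L$-module is called blunt if all its weights are blunt. By convexity it is enough that its highest weight be blunt.

**0.3. Theorem.** *The map $E\mapsto E|_A$ is a bijection from the blunt irreducible $L$-modules to the irreducible representations $\rho$ of $A$ such that $\mathcal L_\rho$ is cuspidal.*

Cuspidal local systems occur only on distinguished orbits. By Bala and Carter, the gradings in 0.2 are those in which the simple roots have degree $0$ or $1$ and $\dim\mathfrak g_0=\dim\mathfrak g_1$. Hence 0.3 describes all cuspidal local systems in terms of the root datum.

The polytope defined in 0.2 and the statement 0.3 are due to Bertoloni Meli and Koshikawa [BK26]. Their proof uses the list in [L84] and computer calculations for the exceptional groups. Our proof takes from the theory of cuspidal local systems only the fact that they are clean.

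**0.4.** Let $E$ be blunt and let $\rho=E|_A$. Let $M$ be the simple right $\mathcal D$-module on $\mathfrak g$ attached to $\mathcal L_\rho$. Let $F$ be its Hodge filtration, indexed so that $F_{-1}=0\ne F_0$. Using the Killing form $\langle\,,\rangle$ we regard $\operatorname{gr}M$ as a sheaf on $T^*\mathfrak g=\{(x,y)\in\mathfrak g\times\mathfrak g\}$.

We have $M=\bigoplus_dM_d$, where $M_d$ consists of the elements which, viewed as top forms, are homogeneous of degree $d+\frac12\dim\mathfrak g$. For a finite dimensional $G$-module $R$ we set
$$K_R(q,t)=\sum_{k,d}\dim(R\otimes\operatorname{gr}_kM_d)^G\,q^{k+d}t^k .$$
Let $R_j$ be the $j$-eigenspace of $h/2$ on $R$, and let $m$ be the scalar by which $h/2$ acts on $E$.

On $G\times_P(\mathfrak g_{\ge1}\times\mathfrak g_{\ge-1})$ the commutator $[y,x]$ is a section of the vector bundle with fibre $\mathfrak g_{\ge0}$. Let $Z$ be its derived zero scheme, so that $\mathcal O_Z$ is a Koszul complex. It maps properly to $\mathfrak g\times\mathfrak g$. Any $L$-module defines a vector bundle on $Z$.

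Finally, for $z\in A$ let
$$\gamma(z)=q^{n/2}\prod_{i\ge1}\frac{\det(1-q^iz\mid\mathfrak g^e\cap\mathfrak g_i)}{\det(1-q^{i+1}z\mid\mathfrak g^e\cap\mathfrak g_i)} .$$
Up to normalization, this is the adjoint gamma factor of the unramified Langlands parameter $(z,e)$.

**0.5. Theorem.** (a) *We have $\operatorname{gr}M\cong R\Gamma(Z,E\otimes\det V)$. In particular the right hand side is concentrated in degree $0$. If $L_c$ is a maximal compact subgroup of $L$, of volume $1$, then for $|q|,|t|<1$,*
$$K_R(q,t)=q^{-m-3n/2}\int_{L_c}\operatorname{tr}(g,R\otimes E\otimes\det V)\,
\frac{\det(1-g\mid\mathfrak g_{\le-1})\det(1-qtg\mid\mathfrak g_{\le0})}{\det(1-qg\mid\mathfrak g_{\le-1})\det(1-tg\mid\mathfrak g_{\le1})}\,dg .$$

(b) *$K_R$ is a polynomial and $K_R(q,t)=K_R(t,q)$. More precisely, it is a finite sum of polynomials $(qt)^a(q^b+q^{b-1}t+\dots+t^b)$ with $a,b\in\mathbf N$.*

(c) *There is a $G$-equivariant coherent sheaf on $\{(x,y,s)\in\mathfrak g\times\mathfrak g\times\mathbf C;\ [y,x]=sx\}$, flat over the $s$-line, with the following fibres. At $s=0$ it is $\operatorname{gr}M$. At $s=1$ it is the vector bundle with fibre $E$ on the closed subvariety $G\cdot(V\times\{h/2\})=G\times_LV$. We have*
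$$K_R(q,1)=\sum_jq^{j-n/2}\dim(R_j\otimes E\otimes\mathbf C[V])^L .$$

(d) *We have*
$$K_R(q,q^{-1})=|A|^{-1}\sum_{z\in A}\operatorname{tr}(z,\rho)\operatorname{tr}(zq^{h/2},R)\,\gamma(z).$$

**0.6.** Comparing (c) and (d) at $q=1$ gives an identity in invariant theory:
$$\dim(R\otimes E\otimes\mathbf C[V])^L=|A|^{-1}\sum_{z\in A}\operatorname{tr}(z,R\otimes E)\,\gamma(z)|_{q=1}.$$
In type $A$ this is the cycle lemma which counts rational Dyck paths (see 5.1). In types $G_2,F_4,E_8$ the coefficients in (d) are, up to a common factor and signs, degrees of cuspidal unipotent representations of $G(\mathbf F_q)$ (see 5.3).

**0.7.** In type $A$ the spaces $(R\otimes M)^G$ were related to rational Cherednik algebras by Calaque, Enriquez and Etingof [CEE09]. Their characters were computed by Etingof, Gorsky and Losev [EGL15], and the Hodge filtration was determined by Ma [Ma24]. In that case $L$ is a torus and the complement of its open orbit in $V$ has normal crossings. In general it does not; for $E_8$ it is the discriminant hypersurface in $\mathbf C^4\otimes\Lambda^2\mathbf C^5$.

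As far as I know, 0.5(a)–(c) are new outside type $A$. Part (d) is a direct consequence of cleanness and may be known to experts. The use of Hodge modules to produce Cohen–Macaulay sheaves on the commuting variety goes back to Ginzburg [G12].

**0.8.** The proof has two halves. In §2 we show that the inequality defining bluntness makes certain forms on $V$ square integrable; together with duality, this determines the Hodge filtration on $V$. In §3 we start from a cuspidal local system and deform $\operatorname{gr}M$ by the Liouville form of $O$. The deformed sheaf turns out to be a vector bundle on $G\times_LV$, and its fibre is blunt.

## Contents

1. Hodge modules.
2. From blunt weights to local systems.
3. From local systems to blunt weights.
4. The polynomials $K_R$.
5. Comments.

## 1. Hodge modules

**1.1.** All $\mathcal D$-modules are right modules. On an affine variety we identify a sheaf with its sections. By a *Hodge module* we mean a filtered direct summand of the filtered $\mathcal D$-module underlying a mixed Hodge module.

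Let $Y$ be a smooth variety, $U$ a smooth locally closed subvariety, and $\mathcal L$ a local system on $U$ with finite monodromy. Then $IC(U,\mathcal L)$ is a Hodge module; we index its filtration so that $F_{-1}=0\neq F_0$. We use the following results of Saito [S88], [S90], [S91].

(a) *Morphisms of mixed Hodge modules are strict for $F$. The filtered direct image of a Hodge module under a projective morphism is strict, and its cohomology modules are Hodge modules.*

(b) *The associated graded of a Hodge module on $Y$ is Cohen–Macaulay of dimension $\dim Y$. The filtered dual of $IC(U,\mathcal L)$ is $IC(U,\mathcal L^*)$, up to a shift of $F$.*

(c) *If a function $\varphi$ vanishes on the support of a Hodge module, then $F_k\cdot\varphi\subset F_{k-1}$.*

(d) *If $U$ is open and dense, a section of $\omega_U\otimes\mathcal L$ which is square integrable near every point of $Y$ belongs to $F_0IC(U,\mathcal L)$.*

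**1.2.** We recall some standard facts. The group $L$ has finitely many orbits on $V$. The orbit $U=Le\cong L/A$ is open and affine. Under the projective morphism $T^*(G/P)=G\times_P\mathfrak g_{\ge1}\to\mathfrak g$, the inverse image of $O$ is $G\times_P(U+\mathfrak g_{\ge2})$, and it maps isomorphically to $O$. The group $Z_G(e)$ is the semidirect product of $A$ and a unipotent group with Lie algebra $\mathfrak g^e\subset\mathfrak g_{\ge1}$.

Let $j:O\to\mathfrak g$ be the inclusion and let $\rho$ be an irreducible representation of $A$. We say that $\rho$ is *clean* if $j_!\mathcal L_\rho\to Rj_*\mathcal L_\rho$ is an isomorphism. It is *cuspidal* if the parabolic restriction of $IC(O,\mathcal L_\rho)$ to every proper Levi subalgebra is zero.

(a) *$\rho$ is cuspidal if and only if it is clean.*

That cuspidal implies clean is Lusztig's theorem [L86, 23.1]. Conversely, let $\rho$ be clean and let $x$ be a point of a proper Levi subalgebra. The stalk at $x$ of the parabolic restriction is the compactly supported cohomology of $x+\mathfrak u$ with coefficients in $IC(O,\mathcal L_\rho)$, where $\mathfrak u$ is the nilradical. A suitable central cocharacter of the Levi subgroup acts on $x+\mathfrak u$ with $x$ as its only fixed point. Hence this stalk has the same Euler characteristic as $IC(O,\mathcal L_\rho)_x$, which is zero since $x\notin O$. The restriction is perverse [Mi04], and a perverse sheaf all of whose stalks have Euler characteristic zero is zero. This proves (a).

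**1.3.** Let $\tilde O=G/Z_G(e)^0$ and $N=\dim O=\dim\mathfrak g-n$. The group $G\times A\times\mathbf C^*$ acts on $\tilde O$. Here $c\in\mathbf C^*$ acts by right translation by $c^h$, which covers the dilation of $\mathfrak g$ by $c^2$.

We normalize $T^*(G/P)$ in $\tilde O$ and take an equivariant resolution. This gives a smooth variety $X\supset\tilde O$ and a projective equivariant morphism $\pi:X\to\mathfrak g$, such that $D=X-\tilde O$ is a simple normal crossing divisor. For a complex $C$ with an action of $A$ we write $C_\rho=(\rho\otimes C)^A$.

Let $\theta$ be the pullback to $X$ of the canonical $1$-form of $T^*(G/P)$. It is homogeneous of degree $1$. Its value on the Euler vector field is $0$, and its value on the vector field of $\xi\in\mathfrak g$ is $\langle\xi,x\rangle$. Consider the complex
$$\mathcal C=\big(\Omega_X^{N+\bullet}(\log D)\otimes\mathbf C[y,s],\ (\langle y,dx\rangle+s\theta)\wedge\big).$$
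It is bigraded as follows. An $(N-i)$-form which is homogeneous of degree $b$ has $(k,d)=(i,\,b-\frac12\dim\mathfrak g)$. The variables $y,s$ have $(k,d)=(1,-1)$.

Assume that $\rho$ is clean and let $M=IC(O,\mathcal L_\rho)$. Then:

(a) *$R\Gamma(X,\mathcal C|_{s=0})_\rho=\operatorname{gr}M$.*

(b) *For each $p$, the map $R\Gamma(X,\Omega^p(\log D)(-D))_\rho\to R\Gamma(X,\Omega^p(\log D))_\rho$ is an isomorphism.*

Indeed, $\Omega^{N+\bullet}(\log D)(-D)\otimes\mathcal D_X$ and $\Omega^{N+\bullet}(\log D)\otimes\mathcal D_X$ are filtered resolutions of the $!$-extension and the $*$-extension of the Hodge module $\omega_{\tilde O}$ [S90, 3.11]. By cleanness and 1.1(a), the $\rho$-parts of their direct images are both filtered quasi-isomorphic to $M$, compatibly with the inclusion. Passing to the associated graded gives (a). Setting $y=0$ then gives (b).

**1.4.** Let $\mathbf C^*$ act on a smooth variety $X'$, preserving a simple normal crossing divisor $D'$.

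(a) *If all fixed points lie in $D'$, then the vector field of the action is a nowhere vanishing section of the logarithmic tangent bundle.*

This is clear at a point which is not fixed. Consider a fixed point. The component of the fixed locus through it lies in some component of $D'$. Hence the weights on the normal lines to the components of $D'$ through the point are not all zero. These weights are the residues of the vector field.

## 2. From blunt weights to local systems

**2.1.** For an $L$-module $E$ let $\mathcal P_E$ be the quotient of $E\otimes\mathcal D_V$ by the relations
$$v\otimes\xi_V=\xi v\otimes1\qquad(v\in E,\ \xi\in\mathfrak g_0),$$
where $\xi_V$ is the vector field $x\mapsto[\xi,x]$. We filter $\mathcal P_E$ by the order of differential operators. For any $L$-equivariant $\mathcal D$-module $M'$ we have $\operatorname{Hom}(\mathcal P_E,M')=\operatorname{Hom}_L(E,M')$. Hence $\mathcal P_E$ is projective among equivariant modules.

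Let $\mu:T^*V=\mathfrak g_1\times\mathfrak g_{-1}\to\mathfrak g_0$ be the commutator. Its zero fibre is a finite union of conormal bundles, so it is a complete intersection of dimension $n$. Therefore the Chevalley–Eilenberg complex $E\otimes\Lambda^\bullet\mathfrak g_0\otimes\mathcal D_V$ is a filtered resolution of $\mathcal P_E$. Its dual is, up to shift, the same complex for $E^\vee=E^*\otimes(\det V)^{-1}$. We see that:

(a) *$\operatorname{gr}\mathcal P_E=E\otimes\mathbf C[\mu^{-1}(0)]$, and the filtered dual of $\mathcal P_E$ is $\mathcal P_{E^\vee}$ up to a shift of the filtration.*

Replacing $E$ by $E^\vee$ changes the sign of $2\chi+\delta$. Thus $E^\vee$ is blunt if $E$ is.

**2.2.** Let $\omega_0$ be an $L$-invariant volume form on $U$, and let $\mathcal L$ be the local system on $U$ given by $E|_A$. For $v\in E$ the function $g\mapsto g^{-1}v$ on $L$ is a section of $\mathcal O_U\otimes\mathcal L$. Let $\sigma_v$ be its product with $\omega_0$. We show:

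(a) *If $E$ is blunt, then $\sigma_v$ is square integrable near every point of $V$.*

Choose norms invariant under $L_c$. By homogeneity it is enough to prove the finiteness of
$$I=\int_{g\in L,\ |ge|\le1}\|g^{-1}\|_E^2\,dg ,$$
where $dg$ is a Haar measure. Replace $g$ by $gu$ and average over $u$ in a compact neighbourhood of $1$. Since $u\mapsto ue$ is a local diffeomorphism, there is a constant $C$ with
$$I\le C\int_L\|g^{-1}\|_E^2\ \operatorname{vol}\{x\in V;\ |x|\le C,\ |gx|\le1\}\,dg .$$

Write $g=k_1\exp(\lambda)k_2$ with $k_1,k_2\in L_c$ and $\lambda$ a real cocharacter. Up to constants:

- the density of $dg$ is at most $\exp\sum_{\alpha\in\Phi_0}|\alpha(\lambda)|$;
- the volume is at most $\prod_{\alpha\in\Phi_1}\min(1,e^{-2\alpha(\lambda)})=\exp\big(-\delta(\lambda)-\sum_{\alpha\in\Phi_1}|\alpha(\lambda)|\big)$;
- $\|g^{-1}\|_E^2=\max_\chi e^{-2\chi(\lambda)}$, where $\chi$ runs over the weights of $E$.

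The product of these bounds is $\max_\chi\exp\big(-(2\chi+\delta)(\lambda)-w(\lambda)\big)$. By bluntness it is at most $e^{-\epsilon|\lambda|}$ for some $\epsilon>0$. This proves (a).

**2.3.** Let $E$ be irreducible and blunt. We show:

(a) *$\mathcal P_E$ with its order filtration is isomorphic to $IC(U,\mathcal L)$ with its Hodge filtration.*

By 2.2(a) and 1.1(d), the equivariant map $v\mapsto\sigma_v$ defines a filtered morphism $\phi:\mathcal P_E\to IC(U,\mathcal L)$. Over $U$ both modules are vector bundles of rank $\dim E$, equal to their $F_0$, and the $\sigma_v$ span every fibre. So $\phi$ is a filtered isomorphism over $U$.

Apply the same construction to $E^\vee$ and take the filtered dual. By 2.1(a) and 1.1(b) we obtain a filtered morphism $\psi:IC(U,\mathcal L)\to\mathcal P_E$ which is an isomorphism over $U$. The two shifts of filtration agree, as one sees over $U$.

The endomorphism $\psi\phi$ is $L$-equivariant and preserves the lowest step $E\otimes\mathbf C[V]$. Since it commutes with $h$, it preserves $E\otimes1$. By Schur's lemma it is a scalar, and this scalar is nonzero. Thus $\phi$ is injective and has a filtered left inverse. Its cokernel is a quotient of $IC(U,\mathcal L)$ supported on $V-U$, hence is zero. This proves (a).

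**2.4.** We keep the assumptions of 2.3. We show:

(a) *$E|_A$ is irreducible and cuspidal, and it determines $E$.*

By 2.3(a), $E$ is the fibre at $0$ of $F_0IC(U,\mathcal L)$. Hence $E|_A$ determines $E$. A decomposition of $E|_A$ would decompose this fibre as an $L$-module, so $E|_A$ is irreducible.

Since $U$ is affine, the $!$-extension of $\mathcal L$ to $V$ is an equivariant $\mathcal D$-module. It maps onto $IC(U,\mathcal L)$ and has no nonzero quotient supported on $V-U$. As $IC(U,\mathcal L)=\mathcal P_E$ is projective, the two modules are equal. Applying this to $E^\vee$ and dualizing, we see that $IC(U,\mathcal L)$ is also the $*$-extension.

It follows that the $!$-extension and the $*$-extension of $\mathcal L_\rho$, $\rho=E|_A$, from $O$ to $G\times_P\mathfrak g_{\ge1}$ agree. This variety is proper over $\mathfrak g$, so $\rho$ is clean. Now use 1.2(a).

## 3. From local systems to blunt weights

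**3.1.** In this section $\rho$ is cuspidal and $M=IC(O,\mathcal L_\rho)$. Let $T_\bullet\otimes\mathbf C[x,y]$ be the minimal graded $G$-equivariant free resolution of $\operatorname{gr}M$. Let $\kappa(\lambda)=\frac12\sum_{\alpha\in\Phi}|\alpha(\lambda)|$. We shall prove:

(a) *Every weight $\nu$ of every $T_i$ satisfies $\nu(\lambda)<\kappa(\lambda)$ for all $\lambda\ne0$.*

Since $\kappa-\nu$ is linear on the cones of a rational fan, we may assume that $\lambda$ is integral. Let $\mathfrak g^+$ be the sum of the weight spaces of $\lambda$ in $\mathfrak g$ of weight $\ge0$, and let $X^+=\pi^{-1}(\mathfrak g^+)$. In 3.2 we show:

(b) *For each $p$, all weights of $\lambda$ on $H^*_{X^+}(X,\Omega^p(\log D))_\rho$ are negative.*

We deduce (a) from (b). By 1.3(a), the complex $T_\bullet\otimes\mathbf C[x]$ represents $\bigoplus_pR\Gamma(X,\Omega^p(\log D))_\rho[N-p]$. The local cohomology of $\mathbf C[x]$ along $\mathfrak g^+$ lies in one degree. Its weights are $\le-\kappa(\lambda)$, and its part of weight $-\kappa(\lambda)$ is free of rank one over $\mathbf C[\mathfrak g^\lambda]$.

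Let $r$ be the largest weight of $\lambda$ on $T_\bullet$, and let $T_\bullet^r$ be the corresponding weight space. In weight $r-\kappa(\lambda)$, the local cohomology of $T_\bullet\otimes\mathbf C[x]$ is computed by $T^r_\bullet\otimes\mathbf C[\mathfrak g^\lambda]$. This is a nonzero bounded complex of free modules whose differential vanishes at $0$, so it is not acyclic. By (b) we have $r<\kappa(\lambda)$.

**3.2.** We prove 3.1(b). The argument combines the weight estimate of Teleman [T00] with the localization arguments of [CL73] and [AB83].

Since $\pi$ is proper, $X^+$ is the set of points of $X$ which have a limit under $\lambda(c)$ as $c\to0$. It is the union of the attracting cells $S$ of the components $B$ of $X^\lambda$. The cells can be ordered so that each initial union is closed.

Let $N_+,N_-$ be the parts of positive and of negative weight of the normal bundle of $B$, and let $b=\operatorname{rank}N_-$. The map $S\to B$ is affine. The direct image on $B$ of the only nonzero local cohomology sheaf $\mathcal H^b_S(\Omega^p)$ has a filtration with associated graded
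$$\Lambda^p(\Omega^1_B\oplus N_+^*\oplus N_-^*)\otimes\operatorname{Sym}N_+^*\otimes\operatorname{Sym}N_-\otimes\det N_- .$$
All weights here are $\le0$, and the part of weight $0$ is $\Omega_B^{p-b}$. Hence $H^*_{X^+}(X,\Omega^p)$ has no positive weights. The isomorphism 1.3(b) factors through $R\Gamma(X,\Omega^p)_\rho$, so the space in 3.1(b) has no positive weights either.

It remains to exclude the weight $0$. Write $\Gamma^0_S$, $\Gamma^0_{X^+}$ for the parts of weight $0$ of $R\Gamma_S$, $R\Gamma_{X^+}$. For $\mathcal A=\Omega(\log D)(-D)$, $\Omega$ or $\Omega(\log D)$, let $\mathcal A^{\le p}$ be the complex
$$\mathcal A^p\to\mathcal A^{p-1}\to\dots\to\mathcal A^0$$
whose differential is contraction with the vector field of $\lambda$. It is a subcomplex of $\mathcal A^{\le N}$. We claim:

(a) *The map $\Gamma^0_{X^+}(\Omega^{\le p})\to\Gamma^0_{X^+}(\Omega^{\le N})$ is injective on cohomology.*

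Contraction induces zero on the sheaves $\Omega_B^{p-b}$ above, since the vector field vanishes on $B$. So (a) holds with $X^+$ replaced by a single cell.

The complex $\Omega^{\le N}$ is exact outside $X^\lambda$. Hence it is a direct sum of complexes supported on the various $B$, and the connecting maps in its long exact sequences of local cohomology vanish.

Now take a closed cell $S$ in a union of cells, and the corresponding long exact sequence for $\Omega^{\le p}$. Its connecting map has target $H^*\Gamma^0_S(\Omega^{\le p})$, which injects into $H^*\Gamma^0_S(\Omega^{\le N})$. So this connecting map vanishes too. Then (a) follows by induction on the number of cells.

By 1.3(b), the map $\Gamma^0_{X^+}(\Omega(\log D)(-D)^{\le p})_\rho\to\Gamma^0_{X^+}(\Omega^{\le p})_\rho$ is injective on cohomology. By (a), so is its composition with the map to $\Gamma^0_{X^+}(\Omega^{\le N})_\rho$. This composition factors through $\Gamma^0_{X^+}(\Omega(\log D)(-D)^{\le N})_\rho$.

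Since $e$ is distinguished, $\lambda$ has no fixed point on $\tilde O$. By 1.4(a), the complex $\Omega(\log D)(-D)^{\le N}$ is therefore exact. Hence $\Gamma^0_{X^+}(\Omega(\log D)(-D)^{\le p})_\rho=0$ for all $p$. Taking successive quotients and using 1.3(b) again, we get $\Gamma^0_{X^+}(\Omega^p(\log D))_\rho=0$. This proves 3.1(b).

**3.3.** The cohomology modules $H^i$ of $R\Gamma(X,\mathcal C)_\rho$ are finitely generated bigraded modules over $\mathbf C[x,y,s]$. Contraction with the vector field of $\xi\in\mathfrak g$ is a homotopy to zero for multiplication by
$$\langle y,[\xi,x]\rangle+s\langle\xi,x\rangle=\langle\xi,sx-[y,x]\rangle .$$
So the $H^i$ are sheaves on the scheme $[y,x]=sx$.

By 1.3(a) and the long exact sequence for multiplication by $s$, we have $H^i=sH^i$ for $i\ne0$. Hence $H^i=0$ for $i\neq0$. The same sequence shows that $s$ is injective on $\mathcal F:=H^0$ and that $\mathcal F/s\mathcal F=\operatorname{gr}M$. Being graded, $\mathcal F$ is then flat over $\mathbf C[s]$. It is Cohen–Macaulay by 1.1(b), and its minimal resolution has terms $T_i\otimes\mathbf C[x,y,s]$.

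Let $\mathcal F_1=\mathcal F/(s-1)\mathcal F$, and let $Y$ be the scheme $[y,x]=x$. We obtain:

(a) *$\mathcal F_1$ is a Cohen–Macaulay sheaf on $Y$ of pure dimension $\dim\mathfrak g$. It has a $G$-equivariant resolution with terms $T_i\otimes\mathbf C[x,y]$.*

Over $O$, the complex $\mathcal C|_{s=1}$ is the Koszul complex of a section transversal to zero. Moreover $\omega_O$ is trivialized by the symplectic volume form. Hence:

(b) *Over $x\in O$, the sheaf $\mathcal F_1$ is the pullback to $Y$ of $\omega_O\otimes\mathcal L_\rho$. Its fibre at $(e,h/2)$ is $\rho$.*

**3.4.** Let $(e',h',f')$ be an $\mathfrak{sl}_2$-triple, possibly zero, with $e'\notin O$. We show:

(a) *The point $(e',h'/2)$ is not in the support of $\mathcal F_1$.*

Let $\mathcal S=e'+\mathfrak g^{f'}$ and $\Sigma=\mathcal S\times(h'/2+[\mathfrak g,f'])$. Then $\Sigma$ is an affine subspace of $\mathfrak g\times\mathfrak g$ of codimension $\dim\mathfrak g$. Let $\mathcal G$ be the direct image on $\mathcal S$ of the derived restriction of $\mathcal F_1$ to $\Sigma$.

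The map $[\mathfrak g,f']\to\mathfrak g/\mathfrak g^{f'}$, $u\mapsto[u,x]$, is injective for $x=e'$, hence for $x\in\mathcal S$ near $e'$. Suppose that $(x,h'/2+u)\in\Sigma\cap Y$ with $x$ near $e'$. Then $[u,x]=x-[h'/2,x]\in\mathfrak g^{f'}$. So $u=0$, and then $x=e'$.

Thus, over a neighbourhood of $e'$, $\Sigma$ meets $Y$ in a single point. If this point is in the support of $\mathcal F_1$, then by 3.3(a) the equations of $\Sigma$ form a regular sequence on $\mathcal F_1$ there. In that case $\mathcal G$ is, near $e'$, a nonzero module of finite length in a single degree. It is therefore enough to show that the Euler characteristic of $\mathcal G$ at $e'$ is zero.

Since $G\times\mathcal S\to\mathfrak g$ is smooth, $X'=\pi^{-1}(\mathcal S)$ is smooth and $D'=D\cap X'$ has simple normal crossings. We have an exact sequence
$$0\to[\mathfrak g,f']\otimes\mathcal O_{X'}\to\Omega^1_X(\log D)|_{X'}\to\Omega^1_{X'}(\log D')\to0,$$
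where $u\in[\mathfrak g,f']$ maps to $\langle u,dx\rangle$. In the restriction of $\mathcal C|_{s=1}$ to $\Sigma$, the variables $u$ and the first term of this sequence form a Koszul resolution. Hence, up to a shift,
$$\mathcal G=R\pi_*(\Omega^\bullet_{X'}(\log D'),\eta\wedge)_\rho,\qquad\eta=\langle h'/2,dx\rangle+\theta .$$

Let $v$ be the Euler vector field minus the vector field of $h'/2$. Then $2v$ generates an action of $\mathbf C^*$ on $X'$ commuting with $A$. The only fixed point in $\mathcal S$ is $e'\notin O$, so $v$ is a nowhere vanishing logarithmic vector field by 1.4(a). By 1.3 we have
$$\eta(v)=\langle h'/2,x\rangle-\langle h'/2,x\rangle=0.$$
Thus $\eta$ is a section of the subbundle $v^\perp$ of $\Omega^1_{X'}(\log D')$, and the quotient by $v^\perp$ is trivial. Setting $\mathcal H=R\pi_*(\Lambda^\bullet v^\perp,\eta\wedge)_\rho$, we get a distinguished triangle
$$\mathcal H\to\mathcal G\to\mathcal H[-1].$$

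Where $\mathcal G$ vanishes, the bounded complex $\mathcal H$ is isomorphic to $\mathcal H[-2]$, so it vanishes as well. Hence $\mathcal H$ has cohomology of finite length at $e'$. The triangle now shows that the Euler characteristic of $\mathcal G$ at $e'$ is zero. This proves (a).

**3.5.** If $(x,y)\in Y$ then $x$ is nilpotent. The fibre of $Y$ over a nilpotent element $e'$ is $h'/2+\mathfrak g^{e'}$. So the part of $Y$ over a nilpotent orbit is irreducible of dimension $\dim\mathfrak g$, and the closures of these parts are the irreducible components of $Y$.

By 3.3 and 3.4(a), the support of $\mathcal F_1$ is the component belonging to $O$. This is the smooth variety $G\cdot(V\times\{h/2\})=G\times_LV$. The scheme $Y$ is smooth at $(e,h/2)$, because $[\mathfrak g_0,e]=\mathfrak g_1$. Since $\mathcal F_1$ has no embedded points, it is a sheaf on the reduced variety $G\times_LV$. Being Cohen–Macaulay of full dimension, it is locally free there.

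An $L$-equivariant vector bundle on $V$ is graded by $h$, hence is of the form $E\otimes\mathcal O_V$ for an $L$-module $E$. By 3.3(b) we have $E|_A=\rho$. In particular $E$ is irreducible. We show:

(a) *$E$ is blunt.*

The derived fibre of $\mathcal F_1$ at the $L$-fixed point $(0,h/2)$ is $E\otimes\Lambda^\bullet(\mathfrak g/V\oplus\mathfrak g_0)^*$. By 3.3(a), its weights are weights of $T_\bullet$. The largest value at $\lambda$ of a weight of this exterior algebra is $\kappa(\lambda)+\frac12(\delta(\lambda)-w(\lambda))$. So 3.1(a) gives $(2\chi+\delta)(\lambda)<w(\lambda)$ for every weight $\chi$ of $E$ and every $\lambda\ne0$. Replacing $\lambda$ by $-\lambda$ completes the proof of (a).

Together with 2.4(a), this proves Theorem 0.3 and the first assertion of 0.5(c).

## 4. The polynomials $K_R$

**4.1.** We return to the setting of 0.4. Let $\mathcal N$ be the $P$-equivariant Hodge module on $\mathfrak g=V\times\mathfrak g_{\ge2}\times\mathfrak g_{\le0}$ which is the external product of $IC(U,\mathcal L)$, of $\omega_{\mathfrak g_{\ge2}}$, and of the simple module supported at $0\in\mathfrak g_{\le0}$.

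By 2.3(a), its Hodge filtration is the order filtration generated by $E\otimes(\det\mathfrak g_{\ge2})^{-1}$. The form $\sigma_v$ is homogeneous of degree $-m$. So the generators lie in $\mathcal N_{d_0}$, where
$$d_0=-m+\dim\mathfrak g_{\ge2}-\tfrac12\dim\mathfrak g=-m-3n/2 .$$
By 2.1(a) we have
$$\operatorname{gr}\mathcal N=E\otimes(\det\mathfrak g_{\ge2})^{-1}\otimes\mathbf C[Z_0].$$
Here $Z_0\subset\mathfrak g_{\ge1}\times\mathfrak g_{\ge-1}$ is the complete intersection on which the $\mathfrak g_0$-component of $[y,x]$ vanishes.

Let $\tilde{\mathcal N}=\omega_{G/P}\otimes(G\times_P\mathcal N)$ be the corresponding $G$-equivariant Hodge module on $G/P\times\mathfrak g$. By 1.2 and 2.4, its direct image on $\mathfrak g$ is $M$. Thus, by 1.1(a),

(a) *$M=R\Gamma(G/P,\Lambda^{-\bullet}T_{G/P}\otimes\tilde{\mathcal N})$ as filtered complexes, where the $k$-th step on the right is formed by the $\Lambda^iT_{G/P}\otimes F_{k-i}\tilde{\mathcal N}$.*

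The diagonal vector field of $\xi\in\mathfrak g$ preserves each $F_k\tilde{\mathcal N}$, so it acts as zero on $\operatorname{gr}\tilde{\mathcal N}$. Hence its component along $G/P$ acts as multiplication by $\langle\xi,[y,x]\rangle$.

The associated graded of the complex in (a) is therefore the Koszul complex of the section $[y,x]\in\mathfrak g_{\ge1}$ on $G\times_PZ_0$. Its coefficients are
$$\det\mathfrak g_{\ge1}\otimes E\otimes(\det\mathfrak g_{\ge2})^{-1}=E\otimes\det V .$$
Since $Z_0$ is a complete intersection, this Koszul complex is quasi-isomorphic to $\mathcal O_Z\otimes E\otimes\det V$. This proves the isomorphism in 0.5(a).

**4.2.** For a $P$-module $W$, the $G$-invariants in $R\Gamma(G/P,G\times_PW)$ are computed by the complex $(\Lambda^\bullet\mathfrak g_{\ge1}^*\otimes W)^L$. We apply this to
$$W=R\otimes E\otimes\det V\otimes\operatorname{Sym}\mathfrak g_{\ge1}^*\otimes\operatorname{Sym}\mathfrak g_{\ge-1}^*\otimes\Lambda^\bullet\mathfrak g_{\ge0}^* .$$
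In the monomial $q^{k+d}t^k$, the factor $E\otimes\det V$ contributes $q^{d_0}$. The generators of the last three factors contribute $q$, $t$ and $qt$ respectively. Taking Euler characteristics and using $\mathfrak g_{\ge i}^*=\mathfrak g_{\le-i}$, we obtain the integral in 0.5(a).

**4.3.** The variables $y,s$ have $k+d=0$, so $\mathcal F_1$ is graded by $k+d$. The $\mathbf C[s]$-module $(R\otimes\mathcal F)^G$ is graded, bounded below and torsion free, hence free. Therefore $K_R(q,1)$ is the graded dimension of
$$(R\otimes\mathcal F_1)^G=\bigoplus_j(R_j\otimes E\otimes\mathbf C[V])^L .$$

Evaluation at $(e,h/2)$ embeds the $j$-th summand in $(R_j\otimes\rho)^A$. The invariant section over $O$ attached to a vector of $(R_j\otimes\rho)^A$ is homogeneous of degree $j$. The symplectic volume form is homogeneous of degree $N/2$. By 3.3(b), the $j$-th summand has degree $j+N/2-\frac12\dim\mathfrak g=j-n/2$.

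This completes the proof of 0.5(c). It also shows that

(a) *$(R\otimes M)^G$ is finite dimensional.*

**4.4.** Let $Q=\langle x,x\rangle$ and let $\Delta$ be the corresponding Laplacian. They commute with $G$. They map $M_d$ to $M_{d+2}$ and $M_{d-2}$ respectively, and their commutator acts on $M_d$ as $\pm4d$. Hence they generate an action of $\mathfrak{sl}_2$ on $(R\otimes M)^G$, with weights $d$. We show:

(a) *$F_kM\cdot Q\subset F_{k-1}M$ and $F_kM\cdot\Delta\subset F_{k+1}M$.*

The first inclusion is 1.1(c). For the second we use the Fourier transform, which interchanges $x$ and $\partial$ up to sign.

The transform of $\xi_V$ is $\xi_{V^*}-\operatorname{tr}(\xi,V)$. So the transform of $\mathcal P_E$ is the module $\mathcal P_{E\otimes\det V}$ on $V^*=\mathfrak g_{-1}$. Since $2(\chi+\delta)-\delta=2\chi+\delta$, the module $E\otimes\det V$ is blunt for the triple $(f,-h,e)$. Thus 2.3(a) applies to it.

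It follows that the transform of $\mathcal N$ is a Hodge module. Its Hodge filtration $\hat F$ is obtained from the same generators by applying operators of bounded degree in $x$. Counting degrees in the Weyl algebra gives
$$F_k\mathcal N_d=\hat F_{k+d-d_0}\mathcal N_d .$$

The complex in 4.1(a), filtered by means of $\hat F$, computes the direct image of the transform of $\tilde{\mathcal N}$. So by 1.1(a) the transform $\hat M$ of $M$ is a Hodge module for the induced filtration $\hat F$, and $F_kM_d=\hat F_{k+d-d_0}M_d$.

By 4.3(a), $\Delta$ is locally nilpotent on $M$. This means that $\hat M$ is supported on the quadric $Q=0$. Applying 1.1(c) to $\hat M$, we get
$$F_kM_d\cdot\Delta\subset\hat F_{k+d-d_0-1}M_{d-2}=F_{k+1}M_{d-2}.$$
This proves (a).

Since $(R\otimes M)^G$ is a finite dimensional $\mathfrak{sl}_2$-module, the degrees $d$ which occur are integers. By (a), for each integer $r$ the subspace
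$$B_r=\sum_{2k+d\le r}(R\otimes F_kM_d)^G$$
is an $\mathfrak{sl}_2$-submodule. The homogeneous part of degree $r$ of $K_R$ is $(qt)^{r/2}$ times the character of $B_r/B_{r-1}$ evaluated at $(q/t)^{1/2}$. No negative power of $t$ occurs, since $F_{-1}M=0$. This proves 0.5(b).

**4.5.** We have $K_R(q,q^{-1})=\sum_d\dim(R\otimes M_d)^Gq^d$. By cleanness, $M$ is the derived direct image of its restriction to $\mathfrak g-(\bar O-O)$. On this open set, $\operatorname{gr}_kM$ is the bundle on $O$ with fibre $\rho\otimes\operatorname{Sym}^k(\mathfrak g/[\mathfrak g,e])$, tensored with $\omega_O$. Also $\mathfrak g/[\mathfrak g,e]=(\mathfrak g^e)^*$.

After tensoring with $R$, the $G$-invariant cohomology of this bundle is computed by
$$\big(R\otimes\rho\otimes\Lambda^\bullet(\mathfrak g^e)^*\otimes\operatorname{Sym}^k(\mathfrak g^e)^*\big)^A .$$
As in 4.3, $R_j$ contributes $j-n/2$ to $d$. A vector of $(\mathfrak g^e\cap\mathfrak g_i)^*$ contributes $-i$ in the exterior algebra. It contributes $-i-1$ in the symmetric algebra, where it is a normal derivative. So only finitely many $k$ contribute to a given $d$.

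Taking Euler characteristics, we obtain
$$K_R(q,q^{-1})=\frac{q^{-n/2}}{|A|}\sum_{z\in A}\operatorname{tr}(z,\rho)\operatorname{tr}(zq^{h/2},R)\prod_{i\ge1}\frac{\det(1-q^{-i}z^{-1}\mid\mathfrak g^e\cap\mathfrak g_i)}{\det(1-q^{-i-1}z^{-1}\mid\mathfrak g^e\cap\mathfrak g_i)} .$$
The product equals $q^{n/2}\gamma(z)$. This proves 0.5(d) and completes the proof of Theorem 0.5.

## 5. Comments

**5.1.** Let $G=SL_r$. Then $e$ is regular, $\Phi_0$ is empty, and $\Phi_1$ consists of the simple roots $\alpha_i$. A weight $-\sum c_i\alpha_i$ is blunt precisely when $0<c_i<1$ for all $i$. There is one such weight for each faithful character of the centre.

Suppose that the centre acts on $R$ by a faithful character. The identity in 0.6 then says that exactly $\frac1r\dim R$ of the weights of $R$, counted with multiplicity, lie in the cone spanned by the positive roots. When $R$ is a symmetric power of $\mathbf C^r$ these weights are rational Dyck paths, and $K_R$ is the rational $q,t$-Catalan polynomial; see [Ma24].

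**5.2.** Suppose that the cuspidal representation $\rho$ is a character with $\rho^2=1$. Then $E=E^\vee$ by 0.3, so $E$ is the character $-\delta/2$. This applies to the symplectic and special orthogonal groups and to $G_2,F_4,E_8$.

For $G_2$ we have $A=\mathfrak S_3$ and $\rho=\operatorname{sgn}$. The values of $\gamma$ on the elements of order $1,2,3$ are
$$\frac{q^2}{(q+1)^2(q^2+q+1)},\qquad\frac{q^2}{(q+1)^2(q^2-q+1)},\qquad\frac{q^2}{q^4+q^2+1}.$$
One finds $K_{\mathfrak g}=1$. If the highest weight of $R$ is twice the highest root, then $K_R=q+t$.

**5.3.** Let $G$ be of type $G_2$, $F_4$ or $E_8$. For the cuspidal local system, $A$ is $\mathfrak S_3$, $\mathfrak S_4$ or $\mathfrak S_5$, and $\rho=\operatorname{sgn}$.

By [L95] (see also [L23, 3.5, 4.3]), for each $z\in A$ there is a cuspidal unipotent representation $\tau_z$ of $G(\mathbf F_q)$ with the following property. The supercuspidal representation induced from it has parameter $(z,e)$, enhanced by a one-dimensional representation of $Z_A(z)$. Reeder's formula for formal degrees [R00] gives
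$$\frac{q^{\dim G/2}\dim\tau_z}{|G(\mathbf F_q)|}=\frac{\gamma(z)}{|Z_A(z)|}.$$
Hence 0.5(d) becomes
$$K_R(q,q^{-1})=\frac{q^{\dim G/2}}{|G(\mathbf F_q)|}\sum_z\operatorname{sgn}(z)\,\dim\tau_z\,\operatorname{tr}(zq^{h/2},R),$$
where $z$ runs over the conjugacy classes of $A$.

The elements $zq^{h/2}$ are pairwise non-conjugate in $G$. So the generic degrees $\dim\tau_z$ are determined by the integrals in 0.5(a), hence by the blunt weight $-\delta/2$.

**5.4.** The stack $Y/G$ of 3.3 is the Lie algebra analogue of the stack of unipotent Langlands parameters, and $V/L$ is a component of both. In [BK26] the blunt $L$-modules arise, up to duality, as the vector bundles on $V/L$ which are expected to correspond to supercuspidal representations. Thus 0.5(c) says that such a bundle degenerates to the associated graded of a cuspidal $\mathcal D$-module.

**5.5.** The computation in 4.1 applies to every block of the generalized Springer correspondence. Let $H$ be a connected semisimple group, and suppose that $G$ is the quotient of a parabolic subgroup of $H$ by its radical. Let $\mathfrak u\subset\mathfrak r$ be the Lie algebras of the unipotent radical and of the radical, and let $P'$ be the inverse image of $P$.

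Let $Z'$ be the derived zero scheme of the section $[y,x]\in\mathfrak g_{\ge0}+\mathfrak u$ on
$$H\times_{P'}\big((\mathfrak g_{\ge1}+\mathfrak u)\times(\mathfrak g_{\ge-1}+\mathfrak r)\big).$$
The argument of 4.1, with $\mathfrak g_{\ge2}$ replaced by $\mathfrak g_{\ge2}+\mathfrak u$, shows that the $\mathcal D$-module induced from $M$ has associated graded $R\Gamma(Z',E\otimes\det V)$.

**5.6.** Our answer to 0.1(i) is relative to the cleanness theorem, whose proof in [L86] uses the classification. Without that theorem, our arguments prove 0.3 and 0.5 with "cuspidal" replaced by "clean".

We have not found a uniform proof that there is at most one cuspidal local system for each central character. The arithmetic/geometric correspondence is quoted in 5.3, not proved again. Neither fact is used in the proofs of 0.3 and 0.5.
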